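\documentclass[leqno,twoside]{amsart}

\usepackage{latexsym,amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\finis}{\hspace*{\fill}$\Box$\medskip}

\begin{document}

\title[the optimal rigidity constant in all dimensions]
{On the optimal constant in the geometric rigidity estimate, in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the optimal constant in the Friesecke-James-M\"uller geometric rigidity estimate on $\R^n$ equals $\sqrt{n}$. The case $n=2$ is due to Lewicka and M\"uller, who left the higher dimensions open. For $n\geq 3$ the constant is therefore larger than Korn's constant, and we show that it is not attained. We also compute the quasiconvex envelope of $\dist^2(\cdot,SO(n))$ on a large set of matrices, which includes all uniform compressions. The proofs rest on a sharp inequality for Jacobians, obtained by counting the zero modes of a Dirac operator.
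\end{abstract}

\maketitle

\section{Introduction and the main results}

Let $\Omega\subset\R^n$ be a bounded, connected, Lipschitz domain. By the geometric rigidity estimate of Friesecke, James and M\"uller \cite{FJM}, there is a smallest constant $\kappa_{nl}(\Omega)<\infty$ such that every $u\in W^{1,2}(\Omega,\R^n)$ satisfies:
\begin{equation}\label{FJM}
\min_{R\in SO(n)}\|\nabla u-R\|_{L^2(\Omega)}\leq\kappa_{nl}(\Omega)\,\|\dist(\nabla u,SO(n))\|_{L^2(\Omega)}.
\end{equation}
Lewicka and M\"uller \cite{LM} introduced the corresponding constant for the whole space:
\begin{equation}\label{kappa}
\kappa_{nl}(\R^n)=\sup_u\ \min_{R\in SO(n)}\frac{\|\nabla u-R\|_{L^2(\R^n)}}{\|\dist(\nabla u,SO(n))\|_{L^2(\R^n)}},
\end{equation}
where $u$ ranges over the maps in $W^{1,2}_{loc}(\R^n,\R^n)$ for which the denominator is finite and nonzero. The linearization of this estimate is Korn's inequality on $\R^n$, whose optimal constant is $\sqrt2$ in every dimension. It was shown in \cite{LM} that $\kappa_{nl}(\R^2)=\sqrt2$ as well. The proof uses the splitting of $2\times2$ matrices into conformal and anticonformal parts, and the case $n\geq3$ was left open. Our main result settles it.

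\begin{theorem}\label{th_main}
For every $n\geq2$ we have:
$$\kappa_{nl}(\R^n)=\sqrt n.$$
On any nonempty open set $\Omega\subset\R^n$, the number $\sqrt n$ is also the optimal constant in:
\begin{equation}\label{dirichlet}
\|\nabla v\|_{L^2(\Omega)}\leq\sqrt n\,\|\dist(\Id+\nabla v,SO(n))\|_{L^2(\Omega)}\qquad\forall v\in W_0^{1,2}(\Omega,\R^n).
\end{equation}
Moreover, $\kappa_{nl}(\Omega)\geq\sqrt n$ for every bounded, connected, Lipschitz domain.
\end{theorem}

The linear and the nonlinear constants thus agree only in the plane. The nearly optimal deformations that we construct in Example \ref{example} contain a thin fold, which is filled with rescaled copies of a reflection of the map $x\mapsto(1-2\log|x|)x$. In the fold, their gradients belong to the set:
$$\mathcal K=\Big\{R\big(\Id+s(\Id-2e\otimes e)\big);\ R\in SO(n),\ s\geq0,\ |e|=1\Big\}.$$
For $n=2$, the set $\mathcal K$ consists of the sums of a rotation and an anticonformal matrix. In that case the supremum in (\ref{kappa}) is attained, and every optimal map has its gradient in $\mathcal K$ \cite{LM}. In higher dimensions $\mathcal K$ still governs the maximizing sequences, but there are no maximizers.

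\begin{theorem}\label{th_stab}
Let $n\geq3$, and let $u\in W^{1,2}_{loc}(\R^n,\R^n)$ satisfy $\dist(\nabla u,SO(n))\in L^2(\R^n)$. Then there is $R_0\in SO(n)$ such that:
\begin{equation}\label{stab}
\int_{\R^n}|\nabla u-R_0|^2+\frac{n-1}{2}\int_{\R^n}\dist^2(\nabla u,\mathcal K)\leq n\int_{\R^n}\dist^2(\nabla u,SO(n)).
\end{equation}
The supremum in (\ref{kappa}) is not attained.
\end{theorem}

Our next result concerns the relaxation of the elastic energy density:
$$W(F)=\dist^2(F,SO(n)).$$
We write $W^{qc}$ for its quasiconvex envelope. The signed singular values of $F$ are denoted by $\lambda_1\geq\ldots\geq\lambda_{n-1}\geq|\lambda_n|$, where $\lambda_n$ has the sign of $\det F$.

\begin{theorem}\label{th_env}
Let $n\geq3$ and $\theta=1-\frac1n$.
\begin{itemize}
\item[(i)] If $\lambda_{n-1}+\lambda_n\geq2\theta$, then $W^{qc}(F)=W(F)$.
\item[(ii)] If $\lambda_{n-1}+\lambda_n\leq2\theta$ and $\lambda_1=\lambda_{n-1}\geq\theta$, then:
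$$W^{qc}(F)=W(F)-(2\theta-\lambda_{n-1}-\lambda_n)^2.$$
\item[(iii)] If $\lambda_1\leq\theta$, then:
$$W^{qc}(F)=\frac1n+\frac{2\theta}{n}\Big(1-\frac{\det F}{\theta^n}\Big).$$
\end{itemize}
In particular, for $\lambda\geq0$, the map $x\mapsto\lambda x$ minimizes $\int W(\nabla u)$ under its own boundary conditions if and only if $\lambda\geq1-\frac1n$.
\end{theorem}

For instance, when $n=3$ we obtain $W^{qc}(F)=\frac79-\frac32\det F$ for $\lambda_1\leq\frac23$. We do not determine $W^{qc}$ at the matrices not covered by (i)--(iii).

\medskip

The three theorems follow from an inequality for Jacobians. Define:
$$\Sigma(F)=\max_{R\in SO(n)}R:F=\lambda_1+\ldots+\lambda_n.$$
The arithmetic-geometric mean inequality gives $\det F\leq(\Sigma(F)/n)^n$. We show that the integrated form of this bound survives when the mass of $\Sigma(\nabla u)$ is spread out by adding the Laplacian of a nonnegative function.

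\begin{theorem}\label{th_jac}
Let $n\geq3$, let $\Omega\subset\R^n$ be open and bounded, and let $u\in W^{1,n}(\Omega,\R^n)$. For every nonnegative $\psi\in W^{2,n}(\Omega)$ with compact support in $\Omega$ there holds:
\begin{equation}\label{jac}
\int_\Omega\det\nabla u\leq\int_\Omega\left(\frac{\Sigma(\nabla u)+\Delta\psi}{n}\right)_+^n.
\end{equation}
\end{theorem}

To prove (\ref{jac}) we replace $u$ by the solution $w$ of a convex problem of linear growth, weighted by $\psi$. The map $w$ has too little regularity for its Jacobian to be used as a null Lagrangian. Instead, we detect the degree of $u$ at a point $y$ through the zero modes of a Dirac operator with potential $k(w-y)$. The minimality of $w$ gives a sharp bound on the second moments of these modes. As $k\to\infty$, they concentrate at preimages of $y$ where $\Sigma(\nabla w)\leq\Sigma(\nabla u)+\Delta\psi$, and the area formula gives (\ref{jac}). We then let $\psi$ solve an obstacle problem and obtain a one-parameter family of quasiconvex functions. An integral over this family is the minorant needed for the rigidity estimate.

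For the history of (\ref{FJM}) and its applications we refer to \cite{Conti}. We know of no published result that gives the value of $\kappa_{nl}(\R^n)$ for any $n\geq3$. Dimension-free bounds in the linear Korn inequality in $L^p$ were obtained in \cite{Cassese}. Zhang \cite{KZhang} proved that $W^{qc}\geq cW$ for some $c>0$. In the plane, $W^{qc}=W-(1-\lambda_1-\lambda_2)_+^2$; see \cite{Silhavy, Martin}. This agrees with the formulas of Theorem \ref{th_env} for $n=2$.

Several of our tools come from other contexts. Up to a null Lagrangian, the function $\ell_1$ of Section \ref{sec_qc} reduces for $n=2$ to the function of Burkholder and \v Sver\'ak. Its quasiconvexity was recently proved in \cite{Agazzi}, also through an auxiliary convex problem. The device of integrating its dilates appears in \cite{BMS}, and related rank-one convex functions in higher dimensions were introduced in \cite{Iwaniec}. Lemma \ref{lem_obstacle} is a form of partial balayage \cite{GS}, which was used in place of the Calder\'on-Zygmund decomposition in \cite{OSS}. The computation of an index by localization is due to Witten \cite{Witten}; see also \cite{Callias, WZhang}. The description of $\Sigma$ as an eigenvalue in Lemma \ref{lem_cliff} is known \cite{SPW}, and bounds of this kind are familiar from scalar curvature rigidity \cite{Llarull, Brendle}.

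\section{Preliminaries}

From now on $n\geq3$, unless stated otherwise. We write $A:B=\tr(A^TB)$, $|A|^2=A:A$ and $(\nabla u)_{ij}=\partial_ju_i$. The divergence of a matrix field is taken row by row, and $\|\cdot\|$ is the $L^2$ norm. A continuous function $f$ is quasiconvex if:
$$\int_{\R^n}\big(f(A+\nabla v)-f(A)\big)\geq0\qquad\forall A\in\R^{n\times n}\quad\forall v\in\mathcal C_c^\infty(\R^n,\R^n).$$

Each matrix can be written as:
\begin{equation}\label{svd}
F=\sum_{l=1}^n\lambda_l\,f_l\otimes e_l',
\end{equation}
with positively oriented orthonormal bases $\{f_l\}$ and $\{e_l'\}$. Then:
$$W(F)=|F|^2-2\Sigma(F)+n=\sum_l(\lambda_l-1)^2.$$
The function $\Sigma$ is convex and positively $1$-homogeneous, hence subadditive. It satisfies:
\begin{equation}\label{sigma}
\Sigma(F)\geq\lambda_1,\qquad\Sigma(a\otimes b)=|a||b|,\qquad\det F\leq\big(\Sigma(F)/n\big)^n.
\end{equation}

Let $\Lambda=\Lambda^{ev}\oplus\Lambda^{odd}$ be the exterior algebra of $\R^n$, with its standard scalar product. For $\xi\in\R^n$, let $\varepsilon(\xi)$ be the exterior multiplication by $\xi$, and put:
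$$c(\xi)=\varepsilon(\xi)-\varepsilon(\xi)^T,\qquad\hat c(\xi)=\varepsilon(\xi)+\varepsilon(\xi)^T,\qquad c_j=c(e_j),\quad\hat c_j=\hat c(e_j).$$
The $2n$ operators $c_j,\hat c_j$ reverse parity and anticommute with each other, and $c_j^2=-1$, $\hat c_j^2=1$. Each product $\hat c_ic_j$ is symmetric. For $\phi\in\Lambda$ we define the matrix:
$$\Gamma(\phi)_{ij}=\langle\hat c_ic_j\phi,\phi\rangle.$$

\begin{lemma}\label{lem_cliff}
For $F$ as in (\ref{svd}), the operators $P_l=\hat c(f_l)c(e_l')$ are commuting symmetric involutions. Every choice of signs corresponds to a one-dimensional joint eigenspace. This eigenspace lies in $\Lambda^{ev}$ if the number of minus signs is even, and in $\Lambda^{odd}$ otherwise. Moreover:
\begin{equation}\label{cliff}
F:\Gamma(\phi)\leq\Sigma(F)|\phi|^2\qquad\forall\phi\in\Lambda^{ev}.
\end{equation}
\end{lemma}
\begin{proof}
The first assertion follows from the anticommutation relations. The operator $c(e_l')$ anticommutes with $P_l$ and commutes with the other $P_i$. Hence the $2^n$ joint eigenspaces have the same dimension, which must be $1$.

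The products $\hat c(f_1)\cdots\hat c(f_n)$ and $c(e_1')\cdots c(e_n')$ do not depend on the choice of the positively oriented bases. Therefore $P_1\cdots P_n=\prod_j\hat c_jc_j$. Since $\hat c_jc_j=1-2\varepsilon(e_j)\varepsilon(e_j)^T$, this product equals $1$ on $\Lambda^{ev}$ and $-1$ on $\Lambda^{odd}$. Finally, $F:\Gamma(\phi)=\sum_l\lambda_l\langle P_l\phi,\phi\rangle$. Changing an even number of signs in $\sum_l\lambda_l$ cannot increase it, because $\lambda_i+\lambda_j\geq0$ for $i\neq j$. This gives (\ref{cliff}).
\end{proof}

The Dirac operator $D=\sum_jc_j\partial_j$ acts on $\Lambda$-valued functions, which we call forms. It is formally self-adjoint and $D^2=-\Delta$. For $\phi,\phi'\in W^{1,2}_{loc}$, with $\phi'$ compactly supported, we have:
\begin{equation}\label{basic}
\int\langle D\phi,D\phi'\rangle=\int\nabla\phi:\nabla\phi',\qquad\big(\dv\Gamma(\phi)\big)_i=2\langle D\phi,\hat c_i\phi\rangle.
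\end{equation}
Consequently, for a smooth vector field $V$ and a compactly supported $\phi\in W^{1,2}$:
\begin{equation}\label{lich}
\|D\phi+\hat c(V)\phi\|^2=\int|\nabla\phi|^2+|V|^2|\phi|^2-\nabla V:\Gamma(\phi).
\end{equation}

\begin{lemma}\label{lem_gauss}
Let $\det F\neq0$. The solutions of $D\phi+\hat c(Fx)\phi=0$ with $\phi\in W^{1,2}(\R^n,\Lambda)$ and $|x|\phi\in L^2$ are the multiples of one Gaussian $G_F$, normalized by $\|G_F\|=1$. The form $G_F$ is even if $\det F>0$ and odd if $\det F<0$, and:
\begin{equation}\label{moment_gauss}
2\int_{\R^n}|Fx|^2|G_F|^2=\sum_l|\lambda_l|.
\end{equation}
\end{lemma}
\begin{proof}
Use the coordinates $x_l=x\cdot e_l'$. By density, (\ref{lich}) holds for $V=Fx$ and for $\phi$ in the stated class. It can be rewritten as:
$$\|D\phi+\hat c(Fx)\phi\|^2=\sum_l\|\partial_l\phi+\lambda_lx_lP_l\phi\|^2.$$
Decompose $\phi$ along the joint eigenspaces of the $P_l$. The right hand side vanishes for a square integrable $\phi$ exactly when $\phi=\exp(-\frac12\sum_l|\lambda_l|x_l^2)\,\omega$, with $P_l\omega=(\operatorname{sgn}\lambda_l)\,\omega$ for all $l$. The claims follow from Lemma \ref{lem_cliff} and a Gaussian integration.
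\end{proof}

We will also use the following facts about the obstacle problem.

\begin{lemma}\label{lem_obstacle}
Let $f\in L^\infty(\R^n)$ satisfy $f\leq-\delta<0$ outside some ball. Then there is a bounded open set $B$, possibly empty, such that $f\leq0$ a.e.\ outside $B$ and $\int_Bf=0$. Moreover, there are nonnegative $\psi_\epsilon\in W^{2,n}(B)$, compactly supported in $B$, such that $\Delta\psi_\epsilon\to-f$ in $L^n(B)$ as $\epsilon\to0$.
\end{lemma}
\begin{proof}
Let $f\leq-\delta$ outside the ball $B_a$. Choose $b>a$ so that $\bar f=\|f\|_{L^\infty}\chi_{B_a}-\delta\chi_{B_b\setminus B_a}$ has zero integral. The Newtonian potential $\bar\psi$ of $\bar f$ is radial and nonincreasing, and it vanishes outside $B_b$. Thus $\bar\psi\geq0$, and $-\Delta\bar\psi=\bar f\geq f$.

Let $\psi$ minimize $\int\frac12|\nabla\psi|^2-f\psi$ among the nonnegative functions in $W_0^{1,2}(B_{b+1})$. By the standard theory \cite[Chapters II and IV]{KS}, $\psi\in W^{2,p}$ for all $p<\infty$, and $-\Delta\psi\geq f$ with equality on $B=\{\psi>0\}$. Also, $\psi$ lies below every nonnegative supersolution. Hence $\psi\leq\bar\psi$ has compact support. Since $\Delta\psi=0$ a.e.\ on $\{\psi=0\}$, we get $f\leq0$ a.e.\ there, and $\int_Bf=-\int\Delta\psi=0$.

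Next, an integration by parts gives:
$$(n-1)\int\frac{|\nabla\psi|^{2n}}{(\psi+\epsilon)^n}=\int\frac{\dv(|\nabla\psi|^{2n-2}\nabla\psi)}{(\psi+\epsilon)^{n-1}}\leq C\Big(\int\frac{|\nabla\psi|^{2n}}{(\psi+\epsilon)^n}\Big)^{\frac{n-1}n}\|\nabla^2\psi\|_{L^n}.$$
Therefore $|\nabla\psi|^2/\psi\in L^n(B)$. Take a smooth $\gamma\geq0$ with $\gamma(s)=0$ for $s\leq1$ and $\gamma(s)=s-2$ for $s\geq3$, and set $\psi_\epsilon=\epsilon\gamma(\psi/\epsilon)$. Then:
$$|\Delta\psi_\epsilon-\Delta\psi|\leq C\big(|\Delta\psi|+|\nabla\psi|^2/\psi\big)\chi_{\{0<\psi<3\epsilon\}}\quad\mbox{a.e. in }B,$$
and the right hand side converges to $0$ in $L^n(B)$.
\end{proof}

\section{The Jacobian inequality: a proof of Theorem \ref{th_jac}}\label{sec_jac}

We may exhaust $\Omega$ by smooth open sets containing $\supp\psi$, and then mollify $u$ and $\psi$. Both sides of (\ref{jac}) are continuous under these approximations. Throughout this section we thus assume that $\partial\Omega$ is smooth, $u\in\mathcal C^\infty(\bar\Omega,\R^n)$ and $0\leq\psi\in\mathcal C_c^\infty(\Omega)$. We set:
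$$M=\max_{\bar\Omega}|u|,\qquad g=\Sigma(\nabla u)+\Delta\psi\in\mathcal C(\bar\Omega).$$

\begin{lemma}\label{lem_w}
There is a measurable map $w:\Omega\to\R^n$, with $|w|\leq M$, such that:
\begin{itemize}
\item[(i)] $w=u$ on $\{\psi=0\}$, and $w$ is approximately differentiable a.e.\ in $\Omega$;
\item[(ii)] for every $|y|\leq M$ and every $\phi\in W^{1,2}(\Omega,\Lambda^{ev})$:
\begin{equation}\label{minimality}
\begin{split}
\int_\Omega|\phi|^2(w-u)\cdot(w-y)\leq{}&\int_\Omega(w-y)\cdot\dv\big(\psi\Gamma(\phi)\big)\\
&+\int_\Omega\psi\,|w-y|\,\big|\nabla|\phi|^2\big|.
\end{split}
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
{\bf 1.} On the convex set of Lipschitz maps $v:\bar\Omega\to\R^n$ with $|v|\leq M$, consider the nonnegative functional:
$$\mathcal E(v)=\int_\Omega\psi\,\Sigma(\nabla v)+\frac12|v-u|^2.$$
Let $w_j$ be a minimizing sequence. Since:
$$\mathcal E(w_i)+\mathcal E(w_j)-2\,\mathcal E\Big(\frac{w_i+w_j}2\Big)\geq\frac14\|w_i-w_j\|^2,$$
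it converges in $L^2$ to some $w$. By (\ref{sigma}), the gradients $\nabla w_j$ are bounded in $L^1_{loc}(\{\psi>0\})$. Hence $w\in BV_{loc}(\{\psi>0\})$, and $w$ is approximately differentiable a.e.\ in $\{\psi>0\}$ \cite[Theorem 3.83]{AFP}.

Let $\chi=\min\{1,\psi/\epsilon\}$. The subadditivity of $\Sigma$ and (\ref{sigma}) yield:
$$\mathcal E\big(\chi w_j+(1-\chi)u\big)\leq\mathcal E(w_j)-\frac12\int_{\{\psi=0\}}|w_j-u|^2+C\epsilon+2M\int_{\{0<\psi<\epsilon\}}|\nabla\psi|.$$
Letting $j\to\infty$ and then $\epsilon\to0$, we see that $w=u$ a.e.\ on $\{\psi=0\}$. We choose the representative for which this holds everywhere on that set. At the density points of $\{\psi=0\}$ the map $w$ is then approximately differentiable. This proves (i).

\smallskip

{\bf 2.} Since $w$ is bounded, it suffices to prove (ii) for $\phi\in\mathcal C^\infty(\bar\Omega,\Lambda^{ev})$. Put $\eta=|\phi|^2$. For small $\tau>0$ the map $(1-\tau\eta)w_j+\tau\eta y$ is admissible. Its gradient is $(1-\tau\eta)\nabla w_j-\tau(w_j-y)\otimes\nabla\eta$. Therefore:
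\begin{equation*}
\begin{split}
\inf\mathcal E\leq\mathcal E(w_j)&-\tau\int\psi\eta\,\Sigma(\nabla w_j)+\tau\int\psi|w_j-y||\nabla\eta|\\
&-\tau\int\eta\,(w_j-u)\cdot(w_j-y)+C\tau^2,
\end{split}
\end{equation*}
with $C$ independent of $j$. By (\ref{cliff}):
$$-\int\psi\eta\,\Sigma(\nabla w_j)\leq-\int\psi\,\Gamma(\phi):\nabla w_j=\int(w_j-y)\cdot\dv\big(\psi\Gamma(\phi)\big).$$
We let $j\to\infty$, divide by $\tau$ and let $\tau\to0$. This gives (\ref{minimality}).
\end{proof}

By \cite[Theorem 3.1.16]{Federer}, there are compact sets $E_1\subset E_2\subset\ldots\subset\Omega$ with $|\Omega\setminus E_j|\to0$ and with the following property. The map $w$ is approximately differentiable at each point of $E_j$, and on $E_j$ the map $w$ and its approximate gradient $\nabla w$ coincide with a $\mathcal C^1$ map and its gradient. Let $E=\bigcup_jE_j$. We call $y\in\R^n$ a {\em good value} if:
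\begin{itemize}
\item[(G1)] $y\notin u(\partial\Omega)$, and $y$ is a regular value of $u$;
\item[(G2)] $\det\nabla w\neq0$ at each point of the set $X=E\cap w^{-1}(y)$;
\item[(G3)] $\displaystyle\lim_{j\to\infty}\ \limsup_{r\to0}\ r^{-n}\big|\{x\in\Omega\setminus E_j;\ |w(x)-y|<r\}\big|=0$.
\end{itemize}
Almost every $y$ is good. For (G1) and (G2) this follows from Sard's theorem. For (G3), consider the image under $w$ of the Lebesgue measure on $\Omega\setminus E_j$. For a.e.\ $y$, the inner limit in (G3) equals $|B_1|$ times the density of the absolutely continuous part of this measure. These densities decrease in $j$, and their integrals are at most $|\Omega\setminus E_j|$. Hence they converge to $0$ a.e.

\medskip

We now fix a good value $y$ with $|y|\leq M$. Let $d=\dist(\cdot,\partial\Omega)$. Choose a smooth function $h\geq1$ on $\Omega$, equal to $d^{-2}$ near $\partial\Omega$, and equal to $1$ on a neighborhood of the compact set $\supp\psi\cup u^{-1}(y)$. For $k\geq1$, define the operators:
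$$D_k=D+kh\,\hat c(w-y),\qquad D_k^u=D+kh\,\hat c(u-y),$$
with the domain:
$$\mathcal H=\{\phi\in W_0^{1,2}(\Omega,\Lambda);\ h\phi\in L^2(\Omega)\}.$$
The following estimate is the main step. Note that it contains no error term.

\begin{lemma}\label{lem_moment}
If $\phi\in\mathcal H$ is even and $D_k\phi=0$, then:
\begin{equation}\label{moment}
2k\int_\Omega h\,|w-y|^2|\phi|^2\leq\int_\Omega g\,|\phi|^2.
\end{equation}
\end{lemma}
\begin{proof}
Write $V=kh(w-y)$ and $\Gamma=\Gamma(\phi)\in W_0^{1,1}(\Omega)$. Since $D\phi=-\hat c(V)\phi$, the second identity in (\ref{basic}) becomes:
\begin{equation}\label{divgamma}
\dv\Gamma=-2|\phi|^2V.
\end{equation}
We multiply it by $u-y$, integrate by parts and use (\ref{cliff}):
\begin{equation}\label{half1}
2k\int h\,|\phi|^2(u-y)\cdot(w-y)=\int\nabla u:\Gamma\leq\int\Sigma(\nabla u)|\phi|^2.
\end{equation}

Next, we apply the first identity in (\ref{basic}) with $\phi'=\psi\phi$. As $D(\psi\phi)=\psi D\phi+c(\nabla\psi)\phi$, it reads:
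$$\int\psi|V|^2|\phi|^2-V\cdot\Gamma\nabla\psi=\int\psi|\nabla\phi|^2-\frac12\Delta\psi\,|\phi|^2.$$
By (\ref{divgamma}), $-V\cdot\dv(\psi\Gamma)=2\psi|V|^2|\phi|^2-V\cdot\Gamma\nabla\psi$. Therefore:
\begin{equation*}
\begin{split}
-\int V\cdot\dv(\psi\Gamma)&=\int\psi\big(|\nabla\phi|^2+|V|^2|\phi|^2\big)-\frac12\int\Delta\psi\,|\phi|^2\\
&\geq\int\psi\,|V|\,\big|\nabla|\phi|^2\big|-\frac12\int\Delta\psi\,|\phi|^2.
\end{split}
\end{equation*}
On $\supp\psi$ we have $h=1$, and elsewhere $w=u$. Combining the last inequality with (\ref{minimality}), we thus obtain:
\begin{equation}\label{half2}
2k\int h\,|\phi|^2(w-u)\cdot(w-y)\leq\int\Delta\psi\,|\phi|^2.
\end{equation}
The sum of (\ref{half1}) and (\ref{half2}) is (\ref{moment}).
\end{proof}

We now describe the concentration of the modes as $k\to\infty$. Let:
$$X_\pm=\{x\in X;\ \pm\det\nabla w(x)>0\}.$$

\begin{lemma}\label{lem_conc}
For a sequence $k\to\infty$, let $\phi_k^1,\ldots,\phi_k^N\in\mathcal H$ be even and orthonormal in $L^2$. Assume that every $\phi$ in their span satisfies:
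\begin{equation}\label{hyp}
\|D_k\phi\|^2+k\int_\Omega h\,|w-y|^2|\phi|^2\leq C\|\phi\|^2,
\end{equation}
with $C$ independent of $k$. Then, after passing to a subsequence, there is a linear isometry $\alpha:\R^N\to\ell^2(X_+)$ such that for every $\xi\in\R^N$ the forms $\phi_k=\sum_i\xi_i\phi_k^i$ satisfy:
\begin{align}
\lim_{k\to\infty}\int_\Omega g\,|\phi_k|^2&=\sum_{x\in X_+}g(x)\,\alpha_x(\xi)^2,\label{conc1}\\
\liminf_{k\to\infty}\ 2k\int_\Omega|w-y|^2|\phi_k|^2&\geq\sum_{x\in X_+}\Sigma(\nabla w(x))\,\alpha_x(\xi)^2.\label{conc2}
\end{align}
If the forms $\phi_k^i$ are odd instead, then there is a linear isometry $\R^N\to\ell^2(X_-)$.
\end{lemma}
\begin{proof}
{\bf 1.} Let $|\xi|=1$. Choose $\chi\in\mathcal C_c^\infty(\Omega)$, supported in $\{h=1\}$ and equal to $1$ on an open neighborhood $\Omega'$ of $\supp\psi\cup u^{-1}(y)$. Then $|w-y|$ is bounded away from $0$ on $\Omega\setminus\Omega'$, and $X\subset\Omega'$. By (\ref{basic}) and (\ref{hyp}):
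\begin{equation}\label{grad}
\|\nabla(\chi\phi_k)\|=\|D(\chi\phi_k)\|\leq C\big(1+\|D_k\phi_k\|+k\|\,|w-y|\phi_k\|\big)\leq C\sqrt k.
\end{equation}
The Sobolev and H\"older inequalities now give:
\begin{equation}\label{sob}
\int_S|\phi_k|^2\leq Ck\,|S|^{2/n}\qquad\mbox{for all measurable }S\subset\Omega'.
\end{equation}
By (G2) and compactness, each $X_j=X\cap E_j$ is finite, and for small $r$:
\begin{equation}\label{balls}
\{x\in E_j;\ |w(x)-y|<r\}\subset\bigcup_{x\in X_j}B(x,C_jr).
\end{equation}
In particular, $X$ is at most countable.

\smallskip

{\bf 2.} Fix $x\in X$, let $F=\nabla w(x)$, and rescale:
$$\tilde\phi_k(z)=k^{-n/4}\phi_k(x+k^{-1/2}z),\qquad\tilde V_k(z)=k^{1/2}\big(w(x+k^{-1/2}z)-y\big).$$
These functions are considered on the sets $k^{1/2}(\Omega'-x)$, which exhaust $\R^n$. By (\ref{hyp}) and (\ref{grad}), the $L^2$ norms of $\tilde\phi_k$, $\nabla\tilde\phi_k$ and $|\tilde V_k|\tilde\phi_k$ are bounded, while $D\tilde\phi_k+\hat c(\tilde V_k)\tilde\phi_k\to0$ in $L^2$. By approximate differentiability, $\tilde V_k\to Fz$ locally in measure.

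Along a subsequence, $\tilde\phi_k\to\tilde\phi$ strongly in $L^2_{loc}$. The products $\hat c(\tilde V_k)\tilde\phi_k$ are bounded in $L^2$ and converge locally in measure, so they converge weakly to $\hat c(Fz)\tilde\phi$. Lemma \ref{lem_gauss} therefore applies and gives $\tilde\phi=\alpha_xG_F$ for some $\alpha_x\in\R$. Here $\alpha_x=0$ unless $G_F$ has the same parity as $\phi_k$.

A diagonal argument produces one subsequence for all $x\in X$ and for all the vectors of a basis of $\R^N$. Then $\alpha_x=\alpha_x(\xi)$ is defined for all $\xi$ and is linear in $\xi$. For large $k$, the balls of radius $Lk^{-1/2}$ around finitely many points of $X$ are disjoint. Hence $\sum_x\alpha_x^2\leq1$. In the even case, (\ref{conc2}) follows in the same way from Fatou's lemma and (\ref{moment_gauss}).

\smallskip

{\bf 3.} We show that no mass is lost. Let $\delta>0$, and put $r=Lk^{-1/2}$. By (\ref{hyp}), if $L$ is large enough, then for all $k$:
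$$\int_{\{|w-y|\geq r\}}|\phi_k|^2\leq CL^{-2}\leq\delta.$$
For large $k$, the set $S_{j,k}=\{x\in\Omega\setminus E_j;\ |w(x)-y|<r\}$ is contained in $\Omega'$. By (\ref{sob}):
$$\int_{S_{j,k}}|\phi_k|^2\leq CL^2\big(r^{-n}|S_{j,k}|\big)^{2/n}.$$
In view of (G3), we may fix $j$ so that the right hand side is at most $\delta$ for all large $k$. By (\ref{balls}), all but $2\delta$ of the mass of $|\phi_k|^2$ then lies in the balls $B(x,C_jLk^{-1/2})$ with $x\in X_j$. In these balls the rescaled forms converge strongly. Since $\delta$ is arbitrary, we get $\sum_x\alpha_x^2=1$. The continuity of $g$ gives (\ref{conc1}).
\end{proof}

The same proof applies to $u$ and $D_k^u$ in place of $w$ and $D_k$. In this case we take $E_j=\{d\geq1/j\}$, so that $X=u^{-1}(y)$. Conditions (G2) and (G3) then follow from (G1). We use this observation in the next lemma, whose proof follows Witten's argument.

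\begin{lemma}\label{lem_index}
For all large $k$, the even solutions $\phi\in\mathcal H$ of $D_k\phi=0$ form a space of dimension at least $\deg(u,\Omega,y)$.
\end{lemma}
\begin{proof}
{\bf 1.} We have $|\nabla(h(u-y))|\leq Ch^{3/2}$, and $|u-y|$ is bounded away from $0$ near $\partial\Omega$. Thus:
$$\big|\nabla(h(u-y)):\Gamma(\phi)\big|\leq\Big(\frac12h^2|u-y|^2+C\Big)|\phi|^2.$$
By (\ref{lich}), for compactly supported $\phi\in W^{1,2}(\Omega,\Lambda)$ we get:
\begin{equation}\label{coercive}
\|\nabla\phi\|^2+\frac{k^2}2\big\|h|u-y|\phi\big\|^2\leq\|D_k^u\phi\|^2+Ck\|\phi\|^2.
\end{equation}
Let $\chi_\epsilon$ be cut-off functions with $\chi_\epsilon=0$ for $d\leq\epsilon$, $\chi_\epsilon=1$ for $d\geq2\epsilon$, and $|\nabla\chi_\epsilon|\leq Ch^{1/2}$. Multiplication by $\chi_\epsilon$ shows that the compactly supported forms are dense in $\mathcal H$. Hence $D_k^u$ is symmetric, and (\ref{coercive}) holds on $\mathcal H$.

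Suppose that $\phi\in L^2$ and that $D_k^u\phi\in L^2$ in the sense of distributions. Then $\phi\in W^{1,2}_{loc}(\Omega)$. The gradients of $\chi_\epsilon h^{-1/2}$ are uniformly bounded, so (\ref{coercive}) applied to $\chi_\epsilon h^{-1/2}\phi$ gives $h^{1/2}\phi\in L^2$. Applying (\ref{coercive}) to $\chi_\epsilon\phi$ then gives $\phi\in\mathcal H$. Thus $D_k^u$ is self-adjoint. Its resolvent is compact, because $\mathcal H$ embeds compactly in $L^2$.

The operator $D_k^u$ reverses parity. Its restriction to the even forms is therefore a Fredholm operator from $\mathcal H\cap L^2(\Omega,\Lambda^{ev})$ to $L^2(\Omega,\Lambda^{odd})$. The index of this restriction is the dimension of the even kernel of $D_k^u$ minus that of the odd kernel. The difference $D_k-D_k^u=k\,\hat c(w-u)$ is compact from $\mathcal H$ to $L^2$, so the restriction of $D_k$ has the same index. It remains to bound this index from below by $N_+-N_-$, where $N_\pm$ is the number of points of $u^{-1}(y)$ at which $\pm\det\nabla u>0$.

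\smallskip

{\bf 2.} For each of the $N_+$ points $x$, multiply the even form $k^{n/4}G_{\nabla u(x)}(k^{1/2}(\cdot-x))$ by a fixed cut-off function equal to $1$ near $x$. We choose the cut-offs to have disjoint supports in $\{h=1\}$. The norms of the resulting forms converge to $1$. Their images under $D_k^u$ are bounded in $L^2$, since $u(x')-y=\nabla u(x)(x'-x)+\mathcal O(|x'-x|^2)$. Hence, for some $C_0$ and all large $k$, the operator $(D_k^u)^2$ has at least $N_+$ eigenvalues in $[0,C_0]$ on the even forms, counted with multiplicity.

By (\ref{coercive}), the span of the odd eigenforms with eigenvalues in $[0,C_0]$ satisfies (\ref{hyp}), with $u$ and $D_k^u$ in place of $w$ and $D_k$. Lemma \ref{lem_conc} shows that its dimension is at most $N_-$ for all large $k$. Finally, $D_k^u$ maps the even eigenspace of each positive eigenvalue of $(D_k^u)^2$ isomorphically onto the odd one. The index is therefore at least $N_+-N_-=\deg(u,\Omega,y)$.
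\end{proof}

\noindent{\bf Proof of Theorem \ref{th_jac}}

\noindent Consider the measurable set:
$$\mathcal A=\{x\in E;\ \det\nabla w(x)>0,\ \Sigma(\nabla w(x))\leq g(x)\}.$$
We claim that every good value $y$ satisfies:
\begin{equation}\label{count}
\deg(u,\Omega,y)\leq\#\big(\mathcal A\cap w^{-1}(y)\big).
\end{equation}
We may assume that $N=\deg(u,\Omega,y)>0$, and hence that $|y|\leq M$. By Lemma \ref{lem_index}, for large $k$ there are $N$ orthonormal even solutions of $D_k\phi=0$. By Lemma \ref{lem_moment} their span satisfies (\ref{hyp}). Passing to the limit in (\ref{moment}) by means of (\ref{conc1}) and (\ref{conc2}), we find:
\begin{equation}\label{limit}
\sum_{x\in X_+}\big(\Sigma(\nabla w(x))-g(x)\big)\,\alpha_x(\xi)^2\leq0\qquad\forall\xi\in\R^N.
\end{equation}
If $\mathcal A\cap X_+$ had fewer than $N$ points, there would be $\xi\neq0$ with $\alpha_x(\xi)=0$ at all of them. Since $\alpha(\xi)\neq0$, the sum in (\ref{limit}) would then be positive. This proves (\ref{count}).

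The area formula holds for $w$ on $E$, because $w$ agrees with a $\mathcal C^1$ map on each $E_j$. Integrating (\ref{count}) in $y$ and using (\ref{sigma}), we conclude:
$$\int_\Omega\det\nabla u=\int_{\R^n}\deg(u,\Omega,y)\,\mathrm dy\leq\int_{\mathcal A}\det\nabla w\leq\int_\Omega\Big(\frac gn\Big)_+^n.$$
\finis

\section{A quasiconvex minorant}\label{sec_qc}

For $t>0$ and $F\in\R^{n\times n}$, let:
$$\delta_t(F)=\Sigma(F)-(n-1)t-t^{1-n}\det F.$$
Let $F\neq0$. By (\ref{sigma}), the function $t\mapsto\delta_t(F)$ is nonnegative at $t=\Sigma(F)/n$, and from there on it decreases strictly to $-\infty$. We denote its unique zero in $[\Sigma(F)/n,\infty)$ by $t_*(F)$, and we put $t_*(0)=0$. The function $t_*$ is continuous, and so is:
$$\ell_t(F)=\begin{cases}\delta_t(F)&\mbox{if }t<t_*(F),\\ 0&\mbox{if }t\geq t_*(F).\end{cases}$$
Directly from the definition:
\begin{equation}\label{ell}
\ell_t(F)\geq\delta_t(F)\ \mbox{ for all }F,\qquad\ell_t(F)\geq0\ \mbox{ if }\Sigma(F)\leq nt.
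\end{equation}

\begin{proposition}\label{prop_qc}
For every $t>0$ the function $\ell_t$ is quasiconvex.
\end{proposition}
\begin{proof}
Let $u(x)=Ax+v(x)$ with $v\in\mathcal C_c^\infty(\R^n,\R^n)$. If $t\leq t_*(A)$, then $\ell_t(A)=\delta_t(A)$. The function $\delta_t$ is quasiconvex, being the sum of a convex function and a null Lagrangian. The inequality at $A$ thus follows from (\ref{ell}).

If $t>t_*(A)$, then $\ell_t(A)=0$ and $\Sigma(A)<nt$. We apply Lemma \ref{lem_obstacle} to $f=\Sigma(\nabla u)-nt$. It gives a bounded open set $B$ with $\int_B\Sigma(\nabla u)=nt|B|$, and with $\Sigma(\nabla u)\leq nt$ a.e.\ outside $B$. Moreover, $\Sigma(\nabla u)+\Delta\psi_\epsilon\to nt$ in $L^n(B)$. Theorem \ref{th_jac} therefore yields:
$$\int_B\det\nabla u\leq t^n|B|.$$
By (\ref{ell}), we conclude that:
$$\int_{\R^n}\ell_t(\nabla u)\geq\int_B\delta_t(\nabla u)\geq nt|B|-(n-1)t|B|-t|B|=0.\qedhere$$
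\end{proof}

Let $J=\diag(1,\ldots,1,-1)$. We will compare the two functions:
\begin{align*}
\Phi(F)&=nW(F)-|F|^2+n,\\
\Psi(F)&=2(1-\det F)+2(n-2)\int_1^\infty\ell_t(JF)\,\mathrm dt.
\end{align*}
The integrand vanishes for $t\geq t_*(JF)$. By Proposition \ref{prop_qc} and Fubini's theorem, $\Psi$ is quasiconvex.

\begin{lemma}\label{lem_alg}
For every $F\in\R^{n\times n}$:
\begin{equation}\label{alg}
\Phi(F)-\Psi(F)\geq\frac{n-1}2\dist^2(F,\mathcal K).
\end{equation}
In addition:
\begin{itemize}
\item[(i)] if $\lambda_1\leq1$, then $\Psi(F)=2(1-\det F)$;
\item[(ii)] if $\lambda_1=\lambda_{n-1}\geq1$, then $\Phi(F)-\Psi(F)=(n-1)(\lambda_{n-1}+\lambda_n-2)^2$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf 1.} The signed singular values of $JF$ are $a_i=\lambda_i$ for $i<n$, and $a_n=-\lambda_n$. Put:
$$S=\Sigma(JF)=\sum_ia_i,\qquad m=\max\{1,t_*(JF)\},\qquad\delta=\delta_m(JF).$$
Then $S\leq nm$ and $\delta\leq0$. Also $m\delta=\delta$, because $\delta=0$ when $m>1$. Since $\Sigma(F)=S-2a_n$, we have:
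$$\Phi(F)=(n-1)\sum_ia_i^2-2n(S-2a_n)+n^2+n.$$
Integrating $\delta_t(JF)$ over $1\leq t\leq m$, we get:
$$\Psi(F)=2+2m^{2-n}\det(JF)+2(n-2)(m-1)S-(n-1)(n-2)(m^2-1).$$
We substitute $m^{2-n}\det(JF)=mS-(n-1)m^2-\delta$ and subtract. The result is:
\begin{equation}\label{diff1}
\begin{split}
\Phi(F)-\Psi(F)={}&(n-1)\Big(\sum_{i<n}(a_i-m)^2+(a_n-m+2)^2\Big)\\
&-4\sum_{i<n}(a_i-m)+2\delta.
\end{split}
\end{equation}
Introduce the quantities:
$$b_i=\frac{a_i}m,\qquad\beta=\sum_{i<n}(b_i-1),\qquad\Pi=\prod_{i<n}b_i.$$
Then $\delta=m(\beta-b_n(\Pi-1))$, so the second line of (\ref{diff1}) equals $-2m(\beta+b_n(\Pi-1))$. The conditions $\delta\leq0$ and $S\leq nm$ become:
\begin{equation}\label{constraints}
\beta\leq b_n(\Pi-1),\qquad b_n\leq1-\beta.
\end{equation}

\smallskip

{\bf 2.} Let $p=\sum_{i<n}(b_i-1)_+$ and $q=\sum_{i<n}(1-b_i)_+$, so that $\beta=p-q$. Since $b_i\geq0$ for $i<n$, we have:
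\begin{equation}\label{product}
1+\beta-pq=(1+p)(1-q)\leq\Pi\leq e^\beta.
\end{equation}
We claim that:
\begin{equation}\label{claim}
\beta+b_n(\Pi-1)\leq pq.
\end{equation}
Suppose first that $b_n\geq0$. If $\beta>0$, then (\ref{constraints}) forces $b_n>0$, $\Pi>1$ and $\beta<1$. It follows that $\beta\leq(1-\beta)(e^\beta-1)<\beta$, which is absurd. Thus $\beta\leq0$ and $\Pi\leq1$, and the left hand side of (\ref{claim}) is nonpositive.

If $b_n<0$ and $\Pi\geq1$, then $\beta\leq b_n(\Pi-1)\leq0$, and again the left hand side is nonpositive. If $b_n<0$ and $\Pi<1$, then $|b_n|\leq b_{n-1}<1$. In this case $b_n(\Pi-1)\leq1-\Pi\leq pq-\beta$, by (\ref{product}). This proves (\ref{claim}).

Now $m\geq1$ and $4pq\leq(p+q)^2\leq(n-1)\sum_{i<n}(b_i-1)^2$. Hence the second line of (\ref{diff1}) is at least $-\frac{n-1}2\sum_{i<n}(a_i-m)^2$. We arrive at:
$$\Phi(F)-\Psi(F)\geq\frac{n-1}2\Big(\sum_{i<n}(\lambda_i-m)^2+(\lambda_n+m-2)^2\Big).$$
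Every matrix with signed singular values $(m,\ldots,m,2-m)$ belongs to $\mathcal K$, so (\ref{alg}) follows.

\smallskip

{\bf 3.} The inequality $\prod_ia_i\geq\sum_ia_i-(n-1)$ holds on the cube $[-1,1]^n$. Indeed, it holds at the vertices, and both sides are affine in each variable. Thus $\lambda_1\leq1$ implies $S\leq n$ and $\delta_1(JF)\leq0$. This means that $t_*(JF)\leq1$, and (i) follows.

If $\lambda_1=\lambda_{n-1}\geq1$, then $\delta_{\lambda_1}(JF)=0$ and $\lambda_1\geq S/n$. Hence $m=\lambda_1$ and $\delta=0$, and (ii) follows from (\ref{diff1}).
\end{proof}

\section{The optimal rigidity constant: an example and proofs of Theorems \ref{th_main} and \ref{th_stab}}

\begin{example}\label{example}
Let $n\geq2$. We construct compactly supported $v\in W^{1,2}(\R^n,\R^n)$ for which the ratio $\int|\nabla v|^2\big/\int W(\Id+\nabla v)$ is arbitrarily close to $n$.

On the unit ball $B_1$, let:
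$$s(x)=-2\log|x|,\qquad\hat x=\frac x{|x|},\qquad\sigma_x=\Id-2\hat x\otimes\hat x.$$
Then $J\sigma_x\in SO(n)$, and:
\begin{equation}\label{s_moments}
\fint_{B_1}s=\frac2n,\qquad\fint_{B_1}s^2=\frac8{n^2}.
\end{equation}
The map $z(x)=(1+s(x))x$ belongs to $W^{1,2}(B_1,\R^n)$ and equals $x$ on $\partial B_1$. Its gradient is $\nabla z=\sigma_x+s\,\Id$. Consequently:
$$\fint_{B_1}W(J\nabla z)\leq n\fint_{B_1}s^2=\frac8n,\qquad\fint_{B_1}|\nabla z-\Id|^2=\fint_{B_1}(ns^2-4s+4)=4.$$
Since the average of $J\nabla z$ is $J$, we also get:
$$\fint_{B_1}|J\nabla z-\Id|^2=4+|J-\Id|^2=8.$$

It remains to create the gradient $J$ on a large set at a small cost. Let $N,\rho\geq1$. Let $p:\R\to\R$ be the Lipschitz function which vanishes outside $(0,N+1)$, with $p'=-2$ on $(0,1)$ and $p'=2/N$ on $(1,N+1)$. Let $\chi:\R^{n-1}\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $[0,\rho]^{n-1}$ and supported in $[-1,\rho+1]^{n-1}$. The map:
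$$u_0(x)=x+\chi(x_1,\ldots,x_{n-1})\,p(x_n)\,e_n$$
has gradient $J$ in the box $Q=(0,\rho)^{n-1}\times(0,1)$. Cover $Q$, up to a null set, by disjoint balls $B(x^i,r_i)\subset Q$. In each of them replace $u_0$ by $u_0(x^i)+r_iJz((x-x^i)/r_i)$, which has the same boundary values. The resulting map has the form $x+v(x)$, with $v\in W^{1,2}$ compactly supported, and:
$$\int|\nabla v|^2\geq8\rho^{n-1},\qquad\int W(\Id+\nabla v)\leq\Big(\frac8n+\frac4N\Big)\rho^{n-1}+C_N\rho^{n-2}.$$
Letting $\rho\to\infty$ and then $N\to\infty$, we see that the lower limit of the ratio is at least $n$. By Theorem \ref{th_stab} below for $n\geq 3$, and by \cite{LM} for $n=2$, the ratio never exceeds $n$.
\finis
\end{example}

\noindent{\bf Proof of Theorem \ref{th_stab}}

\noindent{\bf 1.} Let $v\in\mathcal C_c^\infty(\R^n,\R^n)$. Since $\Psi$ is quasiconvex and $\Psi(\Id)=0$, we have $\int\Psi(\Id+\nabla v)\geq0$. Since $\int\dv v=0$, we also have:
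$$\int\Phi(\Id+\nabla v)=\int nW(\Id+\nabla v)-|\nabla v|^2.$$
Integrating (\ref{alg}) therefore gives:
\begin{equation}\label{stab_v}
\int_{\R^n}nW(\Id+\nabla v)-|\nabla v|^2\geq\frac{n-1}2\int_{\R^n}\dist^2(\Id+\nabla v,\mathcal K).
\end{equation}
Both distance functions are $1$-Lipschitz and vanish at $\Id$. Hence all the terms in (\ref{stab_v}) are continuous with respect to the $L^2$ convergence of $\nabla v$. Every gradient in $L^2(\R^n)$ is an $L^2$ limit of gradients of test functions. This is seen by subtracting the average on a large annulus, cutting off, and mollifying. Thus (\ref{stab_v}) holds for all $v\in W^{1,2}_{loc}$ with $\nabla v\in L^2(\R^n)$.

Now let $u$ be as in the theorem. By scaling, (\ref{FJM}) holds with the same constant on all the balls $B_j$. Let $R_0$ be an accumulation point of the corresponding rotations. By Fatou's lemma, $\nabla u-R_0\in L^2(\R^n)$. The sets $SO(n)$ and $\mathcal K$ are invariant under left multiplication by rotations. Applying (\ref{stab_v}) to $v(x)=R_0^Tu(x)-x$, we obtain (\ref{stab}).

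\smallskip

{\bf 2.} By (\ref{stab}) and the lower bound in Example \ref{example}, the supremum in (\ref{kappa}) equals $\sqrt n$. To show that it is not attained, we assume that $\nabla v\in L^2(\R^n)$ and $\int|\nabla v|^2=n\int W(\Id+\nabla v)$, and we prove that $\nabla v=0$.

By (\ref{stab_v}), $\Id+\nabla v\in\mathcal K$ a.e. Hence:
\begin{equation}\label{structure}
\nabla v=sR\sigma-K,\qquad K=\Id-R,
\end{equation}
where $s\geq0$, the matrix $\sigma$ is a reflection in a hyperplane, and $R$ is the rotation nearest to $\Id+\nabla v$. This rotation is unique, because $\lambda_{n-1}+\lambda_n=2$ on $\mathcal K$. Since $W(\Id+\nabla v)=ns^2$, both $s$ and $K$ belong to $L^2$. Moreover:
$$\sym K=\frac12K^TK\in L^1(\R^n).$$
For $\zeta\in\mathcal C_c^\infty(\R^n,\R^n)$ and $\tau\in\R$, inequality (\ref{stab_v}) applied to $v+\tau\zeta$ shows that:
$$\int n|\nabla v+K+\tau\nabla\zeta|^2-|\nabla v+\tau\nabla\zeta|^2\geq0.$$
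Equality holds at $\tau=0$, and therefore:
\begin{equation}\label{EL}
\dv\big((n-1)\nabla v+nK\big)=0\qquad\mbox{in }\mathcal D'(\R^n).
\end{equation}

\smallskip

{\bf 3.} Let $\mathcal F$ denote the Fourier transform. For a.e.\ $\xi$, the matrix $\mathcal F(\nabla v)(\xi)$ has the form $a(\xi)\otimes\xi$. Thus (\ref{EL}) gives:
$$\mathcal F(\dv v)(\xi)=-\frac n{n-1}\ \frac{\xi\cdot\mathcal F(\sym K)(\xi)\,\xi}{|\xi|^2}.$$
The function $\mathcal F(\sym K)$ is bounded and continuous. By Plancherel's identity and averaging over the directions of $\xi$:
\begin{equation}\label{far}
\lim_{\rho\to\infty}\int e^{-|x|^2/\rho^2}\dv v=-\frac1{n-1}\int\tr K.
\end{equation}
On the other hand, (\ref{structure}) implies:
$$\dv v=(n-2)s-s\tr(K\sigma)-\tr K,$$
where the last two terms are integrable. Since $n\geq3$ and $s\geq0$, monotone convergence in (\ref{far}) yields $s\in L^1$. By (\ref{structure}), $\sym\nabla v\in L^1$ as well.

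The Fourier transform $H$ of $\sym\nabla v$ is then continuous. It satisfies $e\cdot H(\xi)e=0$ whenever $\xi\neq0$ and $e\perp\xi$. Letting $\xi\to0$, we find $H(0)=0$, and in particular $\int\dv v=0$. Now (\ref{far}) gives $\int\tr K=0$. As $\tr K=\frac12|K|^2$, we get $K=0$. By (\ref{EL}), the field $\nabla v\in L^2(\R^n)$ is harmonic, so it vanishes.
\finis

\noindent{\bf Proof of Theorem \ref{th_main}}

\noindent The bound $\kappa_{nl}(\R^n)\leq\sqrt n$ is contained in (\ref{stab}) for $n\geq3$, and it is proved in \cite{LM} for $n=2$. If $\nabla v\in L^2(\R^n)$ and $u(x)=x+v(x)$, then $R=\Id$ is the only rotation for which $\nabla u-R\in L^2(\R^n)$. Hence (\ref{dirichlet}) follows on extending $v$ by zero, and Example \ref{example} gives $\kappa_{nl}(\R^n)\geq\sqrt n$.

The ratio in Example \ref{example} does not change when $v$ is replaced by $\epsilon v((\cdot-x_0)/\epsilon)$. We may thus assume that $v$ is supported in a given open set $\Omega$, which proves the optimality in (\ref{dirichlet}). If $\Omega$ is bounded, then $\fint_\Omega\nabla u=\Id$, so the minimum in (\ref{FJM}) is attained at $R=\Id$. This gives $\kappa_{nl}(\Omega)\geq\sqrt n$.
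\finis

\section{The quasiconvex envelope: a proof of Theorem \ref{th_env}}

Recall from \cite[Theorem 6.9]{Dacorogna} that:
$$W^{qc}(A)=\inf\Big\{\fint_{B_1}W(A+\nabla v);\ v\in W_0^{1,2}(B_1,\R^n)\Big\}.$$
Because $W$ has quadratic growth, the infimum is the same over smooth, compactly supported $v$. The function $W^{qc}$ is rank-one convex. It is invariant under left and right multiplication by rotations, so it suffices to consider diagonal matrices.

\medskip

\noindent{\bf Proof of Theorem \ref{th_env}}

\noindent{\bf 1.} Expanding both sides in terms of $|F|^2$ and $\Sigma(F)$, one checks that:
$$W(\theta F)=\frac1n+\frac\theta n\,\Phi(F).$$
Since $\Psi\leq\Phi$ and $\Psi$ is quasiconvex, it follows that:
\begin{equation}\label{lower}
W^{qc}(\theta F)\geq\frac1n+\frac\theta n\,\Psi(F).
\end{equation}
By parts (i) and (ii) of Lemma \ref{lem_alg}, the envelope $W^{qc}$ is bounded below by the expressions in parts (iii) and (ii) of the theorem, respectively.

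\smallskip

{\bf 2.} For the upper bounds we first show that:
\begin{equation}\label{upper}
W^{qc}(\mu J)\leq W(\mu J)-4\theta^2\qquad\forall\mu\geq\theta.
\end{equation}
With the notation of Example \ref{example}, let $u(x)=(\mu+\theta s(x))Jx$ on $B_1$. This map equals $\mu Jx$ on $\partial B_1$, and:
$$\nabla u-J\sigma_x=J\Big((\mu-1+\theta s)\Id+\frac2n\,\hat x\otimes\hat x\Big).$$
By (\ref{s_moments}):
\begin{equation*}
\begin{split}
\fint_{B_1}W(\nabla u)&\leq\fint_{B_1}n(\mu-1+\theta s)^2+\frac4n(\mu-1+\theta s)+\frac4{n^2}\\
&=n(\mu-1)^2+4(\mu-1)+\frac{8\theta}n+\frac4{n^2}=n(\mu-1)^2+4\mu-4\theta^2.
\end{split}
\end{equation*}
As $W(\mu J)=n(\mu-1)^2+4\mu$, this is (\ref{upper}).

The matrices $\diag(\mu,\ldots,\mu,\lambda)$ with $-\mu\leq\lambda\leq2\theta-\mu$ form a rank-one segment. Along it, the expression in (ii) is affine in $\lambda$. It bounds $W^{qc}$ from above at both endpoints: at one of them by (\ref{upper}), and at the other because it equals $W$ there. Rank-one convexity now proves (ii).

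The expression in (iii) is affine in each entry of a diagonal matrix, while $W^{qc}$ is convex in each entry. It thus suffices to compare them at the vertices of the cube $[-\theta,\theta]^n$. At a vertex with positive determinant we have $W^{qc}\leq W(\theta\,\Id)=\frac1n$. At a vertex with negative determinant, (\ref{upper}) gives $W^{qc}\leq\frac1n+4\theta-4\theta^2=\frac1n+\frac{4\theta}n$. This proves (iii).

\smallskip

{\bf 3.} Let $F=\diag(\lambda_1,\ldots,\lambda_n)$ with $\lambda_{n-1}+\lambda_n\geq2\theta$. Then $\mu=\lambda_{n-1}\geq\theta$. By (ii), we have $W^{qc}(F_0)=W(F_0)$ for $F_0=\diag(\mu,\ldots,\mu,2\theta-\mu)$. The matrix $F-F_0$ is diagonal with nonnegative entries, so $\Sigma(F)=\Sigma(F_0)+\Sigma(F-F_0)$. By subadditivity, for every matrix $H$:
$$\Sigma(F+H)-\Sigma(F)\leq\Sigma(F_0+H)-\Sigma(F_0).$$
Consequently, every $v\in W_0^{1,2}(B_1,\R^n)$ satisfies:
\begin{equation*}
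\begin{split}
\int_{B_1}W(F+\nabla v)-W(F)&=\int_{B_1}|\nabla v|^2-2\big(\Sigma(F+\nabla v)-\Sigma(F)\big)\\
&\geq\int_{B_1}W(F_0+\nabla v)-W(F_0)\geq0.
\end{split}
\end{equation*}
This proves (i). In particular, $W^{qc}(\lambda\,\Id)=W(\lambda\,\Id)$ for $\lambda\geq\theta$.

Finally, let $0\leq\lambda<\theta$ and $F=(\lambda/\theta)\Id$. By (iii), equality holds in (\ref{lower}). Since $F$ lies outside the closed set $\mathcal K$, inequality (\ref{alg}) gives $\Psi(F)<\Phi(F)$. Hence $W^{qc}(\lambda\,\Id)<W(\lambda\,\Id)$, which completes the proof.
\finis

\end{document}
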